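\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\sat}{\operatorname{sat}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ni}{\mathcal N}
\newcommand{\Ui}{\mathcal U}
\newcommand{\sn}{\mathsf n}
\newcommand{\st}{\mathsf t}
\newcommand{\sm}{\mathsf m}
\newcommand{\se}{\mathsf e}
\newcommand{\talk}{\mathsf{talk}}
\newcommand{\listen}{\mathsf{listen}}

\begin{document}

\title{Inequivalence of finite and infinite survival\\ for attractive spin systems in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
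A particle system for which the empty state is a trap can survive in two senses: started from finitely many particles, or in a nontrivial invariant law. For the contact process and Krone's two-stage contact process, which are additive, the two notions have the same critical points. Without additivity, Toom's rule separates them in dimensions two and higher, but this mechanism is not available on the line. We construct a finite range, reflection symmetric, attractive spin system on $\Z$ such that, for a whole interval of death rates, all finite populations die out while the upper invariant law is nontrivial. Throughout this interval, extinction is slower than exponential. Adding rare spontaneous births gives a nonergodic attractive spin system on $\Z$ with strictly positive rates. Thus Gray's ergodic theorem for nearest-neighbour systems does not extend to finite range.
\end{abstract}

\tableofcontents

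\section{Introduction}

A spin system is a continuous-time Markov process in which each site of a grid is empty or occupied, and sites change their state one at a time, at rates determined by the configuration nearby. It is \emph{attractive} if adding particles can only make births more frequent and deaths less frequent. If the empty configuration is a trap, one speaks of \emph{finite survival} when some finite population lives forever with positive probability, and of \emph{infinite survival} when the upper invariant law is nontrivial.

Self-duality makes these notions equivalent for the contact process. Krone \cite{Kro99} asked whether the same holds for his two-stage contact process, or whether there are two distinct critical values. Foxall \cite{Fox15} proved equivalence on $\Z^d$. Campailla and Swart \cite{CS26} recently showed that the critical points agree on every countable group. They deduced this from a sharpness theorem for additive systems, which says that subcritical processes die out exponentially fast.

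Both proofs need additive duality, and it is natural to ask what remains for systems that are merely attractive. The block construction of \cite{BG90,BG94}, which leads from finite to infinite survival, does not need additivity. The converse implication fails in dimensions $d\geq2$. For example, if a birth requires occupied neighbours to the north and to the east, then finite populations cannot leave a rectangle, while Toom's argument gives infinite survival at small death rates \cite{Too80,Dur86}.

On $\Z$ there is a simple reason to expect a positive answer. A long populated interval and a long gap are bounded by the same two interfaces. If intervals shrink, then gaps grow, and since deaths create gaps everywhere, there is no infinite survival. The two notions should therefore differ at most at the one parameter value where the interfaces have equal speeds. The same reasoning suggests that attractive finite range spin systems on $\Z$ with strictly positive rates are ergodic. Gray \cite{Gra82} proved this for nearest-neighbour interactions. G\'acs's counterexamples to the general positive rates conjecture \cite{Gac86,Gac01} are not attractive and have very many local states.

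In this paper, we show that both expectations are wrong. We construct an attractive spin system on $\Z$ with two distinct critical values (Theorem~\ref{T:main}), whose phase transition is not sharp (Theorem~\ref{T:sharp}), and which remains nonergodic when its rates are made strictly positive (Theorem~\ref{T:pos}).

\section{Statement of the results}

\subsection{Definition of the model}

We identify a configuration with its set $\eta\subset\Z$ of occupied sites. A \emph{birth rule} is a function $b\colon2^\Z\to[0,\infty)$ that depends on finitely many coordinates, is nondecreasing, and satisfies $b(\emptyset)=0$. It is \emph{symmetric} if $b(-\eta)=b(\eta)$. For $h\geq0$ and $\delta>0$, the \emph{$(b,h,\delta)$-process} $(\eta_t)_{t\geq0}$ is the spin system in which
\begin{equation}
\eta\mapsto\eta\cup\{x\}\ \text{ at rate }b(\eta-x)+h,\qquad
\eta\mapsto\eta\setminus\{x\}\ \text{ at rate }\delta\qquad(x\in\Z).
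\end{equation}
It is attractive, translation invariant, and of finite range. We write $\P^A$ for its law when $\eta_0=A$. Started from $\Z$ and from $\emptyset$, it converges in law to its upper and lower invariant laws $\overline\nu$ and $\underline\nu$, respectively \cite[Thm~III.2.3]{Lig85}.

\subsection{Finite and infinite survival}

For $h=0$, define
\begin{equation}
\begin{aligned}
\delta_{\rm fin}(b)&:=\sup\big\{\delta:\P^A[\eta_t\neq\emptyset\ \forall t\geq0]>0\text{ for some finite }A\big\},\\
\delta_{\rm inf}(b)&:=\sup\big\{\delta:\overline\nu[0\in\eta]>0\big\},
\end{aligned}
\end{equation}
where $\sup\emptyset:=0$. The following theorem is our main result.

\begin{theorem}[Two critical values]\label{T:main}
There exist a symmetric birth rule $b$ and an $\varepsilon>0$ such that for all $\delta\in[1,1+\varepsilon]$, the $(b,0,\delta)$-process dies out almost surely from every finite initial state, while $\overline\nu[0\in\eta]\geq1/3$. In particular, $\delta_{\rm fin}(b)<\delta_{\rm inf}(b)$.
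\end{theorem}

The next two theorems concern the same $b$ and $\varepsilon$.

\subsection{Failure of sharpness}

In \cite{CS26}, the exponential growth rate of the expected population is shown to be negative throughout the interior of the region where finite populations die out. For our process this is false.

\begin{theorem}[Slow extinction]\label{T:sharp}
There exists a finite set $A$ such that for all $\delta\in[1,1+\varepsilon]$, the $(b,0,\delta)$-process satisfies $\P^A[\eta_t\neq\emptyset]\geq\exp(-t^{1/10})$ for all large $t$. Consequently, $\lim_{t\to\infty}t^{-1}\log\E^A[|\eta_t|]=0$.
\end{theorem}

\subsection{Positive rates}

\begin{theorem}[Nonergodicity with positive rates]\label{T:pos}
For all $h\in(0,\varepsilon]$ and $\delta\in[1,1+\varepsilon]$, the $(b,h,\delta)$-process satisfies $\underline\nu[0\in\eta]\leq1/10$ and $\overline\nu[0\in\eta]\geq1/3$.
\end{theorem}

\subsection{Discussion and outline}

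The spin system executes a monotone program $P_0$, which simulates a program $P_1$ on a larger scale, which simulates $P_2$, and so on. Each program has a variable called its \emph{flag}. Apart from rare accidents, the flag of $P_k$ is raised only where the flag of $P_{k+1}$ is, and births occur only near the flag of $P_0$. In the fully occupied state all flags are raised, and each level keeps up the one below it. A finite population controls only finitely many levels, and its flags come down one after another.

Self-simulation as a way of storing information goes back to Kurdyumov \cite{Kur78} and G\'acs \cite{Gac86,Gac01}. Hierarchical majority votes in an inhomogeneous medium were used by Cirel'son \cite{Cir78}. Our treatment of self-reference is close to that of \cite{DRS12}, and we avoid negations by a version of von Neumann's double line trick \cite{Neu56}.

There are two obstacles to using these ideas here. First, a monotone rule cannot repair a damaged block structure by choosing between competing versions of it. We therefore never repair anything. The units of each level, called \emph{nodes}, are created at rare patterns in the noise, called \emph{seeds}, and expire after a bounded time. The density of seeds will be known only up to a factor that diverges with the level, and the construction tolerates this. Second, continuous time provides no common clock. We therefore use no schedule. Data are passed on when two further seeds happen to occur close together, and during the life of a node its data only accumulate, so the order of events does not matter.

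The range of $b$ is enormous, and we make no claim about simple models. For the two critical values of pair and triplet creation processes on $\Z$, see \cite[Sect.~2.4]{Dur26a} and \cite{Dur26b}. For the positive rates problem for simple systems, see \cite{GM26}, and for the stability of one-dimensional monotone automata under small noise, see \cite{GT18}.

Section~\ref{S:prel} introduces programs, together with an upper and a lower bound on what it means to execute them. Section~\ref{S:sim} defines the programs $P_k$ and shows that both bounds pass from each level to the next. Section~\ref{S:spin} defines $b$ and proves the theorems. The self-referential step is carried out in the appendix.

\section{Preliminaries}\label{S:prel}

\subsection{Scales}

Let $\ell_0$ be a power of four and put $\ell_{k+1}:=\ell_k+\lfloor\ell_k/1000\rfloor$. All statements below hold for $\ell_0$ large enough, uniformly in the \emph{level} $k\geq0$, and implicit constants are absolute. We usually drop the index $k$ and use a prime for level $k+1$. Set
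\begin{equation}
G:=2^\ell,\quad Q:=G^{150},\quad R':=G^{10}R,\quad T':=QT,\quad U':=\ell QU,\quad\kappa':=\kappa+\ell^{-1/2},
\end{equation}
with $R_0:=G_0^{2000}$, $T_0:=\ell_0^{1/2}$, $U_0:=2T_0$, and $\kappa_0:=\ell_0^{-1/2}$. We also need
\begin{equation}
H:=G^{11},\qquad W:=1000R',\qquad r:=R/G^{151},\qquad M:=2^{\lfloor\ell/10\rfloor}.
\end{equation}
We write $f\lesssim g$ if $f\leq2^{O((\log\ell)^2)}g$. Since $\ell_k$ grows geometrically,
\begin{equation}\label{scales}
R\geq G^{2000},\qquad\log_2(RT)=O(\ell),\qquad T\leq U\lesssim T,\qquad\kappa=O(\ell_0^{-1/2}).
\end{equation}

Two space-time points are \emph{within $(\alpha,\beta)$} of each other if their sites differ by at most $\alpha$ and their times by at most $\beta$. \emph{Step} $n$ is the time interval $[nT,(n+1)T)$. The steps of level $k+1$ are called \emph{epochs}, so an epoch consists of $Q$ steps. A \emph{box} is the product of an interval $[jR,(j+1)R)\cap\Z$ and a step. Two boxes are \emph{far apart} if they contain no points within $(10\ell R,10\ell U)$ of each other. Each box is far from all but $\lesssim1$ boxes.

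\subsection{Environments}

A \emph{rank} is an integer $a$ with $\log_2(RT)\leq a\leq\ell^2$. We set
\[
q(a):=RT\,2^{-a}\qquad\text{and}\qquad u(a):=2^{\kappa a}.
\]
An \emph{environment} of level $k$ consists of a set of boxes called \emph{errors} and, for each rank, a set of \emph{sure seeds} $(z,n)\in\Z\times\Z$, where $n$ denotes a step, and a set of \emph{possible seeds} $(z,t)\in\Z\times\R$. Our environments will be functions of the Poisson marks in the graphical representation of the spin system. An environment is \emph{good} if:
\begin{itemize}
\item[(E1)] Its law is invariant under shifts by $R\Z\times T\Z$, and its restriction to a box is determined by the marks within $(2\ell R,2\ell U)$ of that box.
\item[(E2)] A given box is an error with probability at most $2^{-\ell^3}$.
\item[(E3)] A given box contains a sure seed of rank $a$ with probability at least $q(a)/u(a)$, and a possible one with probability at most $q(a)u(a)$.
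\item[(E4)] Given two boxes, possibly equal, the probability that there are possible seeds of rank $a$ at two different sites, one in each box, is at most $(q(a)u(a))^{3/2}$.
\end{itemize}
By (E1), boxes that are pairwise far apart are independent. We assume no independence between different ranks, or between seeds and errors.

Seeds of the three ranks for which $q(a)$ equals $G^{-158}$, $G^{-110}$, and $G^{-24}$ are called \emph{node seeds}, \emph{talk seeds}, and \emph{listen seeds}, respectively. By (\ref{scales}), these ranks satisfy $u(a)\leq G$.

\subsection{Programs}

A \emph{value} is a subset of the square $\square:=[-G^{170},G^{170})^2\cap\Z^2$. We use $\square$ and $\emptyset$ as the truth values \emph{on} and \emph{off}. A \emph{circuit} is a finite acyclic network of binary gates $\cap,\cup$ and unary gates
\[
S_wV:=(V+w)\cap\square\quad(w\in\Z^2),\qquad
\sat V:=\begin{cases}\square&\text{if }V\neq\emptyset,\\ \emptyset&\text{if }V=\emptyset.\end{cases}
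\]
All circuits are monotone. A circuit can intersect $V$ with a fixed rectangle, by forming $V\cap S_w\sat V\cap S_{\tilde w}\sat V$ for suitable $w,\tilde w$.

A \emph{program} of level $k$ has finitely many \emph{variables} $v$, one of which is the \emph{flag} $F$. For each $v$ and each integer $|d|\leq2R$, it specifies a variable $v[d]$ and a vector $w(v,d)$. It also specifies a circuit with one output for each variable. The inputs of this circuit are a \emph{read} $\hat v$ for each variable, and a truth value $s^a_{p,c}$ for each rank $a$, integer $1\leq p\leq\ell^2$, and residue $c$ modulo $p$.

Given an environment, there are two ways to supply these inputs. Let $\tau\in(0,1)$ be a constant, the same for all levels, that will be fixed in Section~\ref{S:spin}.

\medskip\noindent\textbf{Upper evaluation.} Let $X=(X_v(x,t))$ be a field of values on $\Z\times\R$. At $(x,t)$, we set
\begin{equation}\label{upper}
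\hat v:=\bigcup_{|d|\leq2R}\ \bigcup_{t-U\leq s\leq t-\tau}S_{w(v,d)}X_{v[d]}(x+d,s).
\end{equation}
We turn $s^a_{p,c}$ on if there is a possible seed $(z,s)$ of rank $a$ with $|z-x|\leq\ell R$, $t-U\leq s\leq t$, and $z-x\equiv c\pmod p$. We call $X$ \emph{sound} if it is empty at negative times and, at each point outside the errors, each $X_v$ is contained in the corresponding output.

\medskip\noindent\textbf{Lower evaluation.} Let $Y=(Y_v(x,n))$ be a field of values indexed by sites and steps. At $(x,n)$, we set
\begin{equation}\label{lower}
\hat v:=\bigcup_I\ \bigcap_{d\in I}S_{w(v,d)}Y_{v[d]}(x+d,n-1),
\end{equation}
where $I$ runs over the integer intervals $[j,j+R]\subset[-2R,2R]$. We turn $s^a_{p,c}$ on if there is a sure seed $(z,n)$ of rank $a$ with $|z-x|\leq R$ and $z-x\equiv c\pmod p$. The point $(x,n)$ is \emph{licensed} if $Y_F(\,\cdot\,,n-1)=\square$ on $x+I$ for some such $I$. Given $L$, it is \emph{working} if it is licensed, lies outside the errors, and has $|x|\leq L$. We call $Y$ \emph{$L$-complete} if each $Y_v$ contains the corresponding output at all working points, and $Y_v(x,n)=\square$ whenever $|x|\leq L$ and $n\leq-2$.

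\medskip
A \emph{tube} is a sequence of intervals $[x_j-R,x_j+R]$ in consecutive steps, with $|x_{j+1}-x_j|\leq R$. For each site $x$ in one interval of a tube, the preceding interval contains a set $x+I$ with $I$ as in (\ref{lower}). Information therefore travels along tubes.

\subsection{Signals and beacons}

A \emph{signal} $\sigma=(\sigma_{p,c})$ is a family of gates or inputs that take truth values, indexed by $1\leq p\leq\ell^2$ and $c$ modulo $p$. An example is $s^a$. We call $\sigma^\circ:=\sigma_{1,0}$ the \emph{presence bit}. At a site $x$, we say that $\sigma$ \emph{shows} $z$ if all components $\sigma_{p,z-x}$ are on, and that it \emph{shows at most} $z$ if all other components are off. By the Chinese remainder theorem, these residues determine $z$ among the sites within distance $10W$ of $x$.

A \emph{beacon} spreads a signal over a bounded region of space-time. It has a \emph{source} signal $\sigma$, a \emph{radius} $\rho\in[10R,W]$, and a \emph{lifetime} $\Lambda\leq4Q$. It uses variables $\mu_{p,c}$ with
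\[
\mu_{p,c}[d]:=\mu_{p,c-d},\qquad w(\mu_{p,c},d):=(\lfloor d/r\rfloor,1),
\]
whose outputs are
\begin{equation}
\mu_{p,c}:=(\hat\mu_{p,c}\cap K)\cup(\sigma_{p,c}\cap K_0).
\end{equation}
Here $K:=\{(i,j):|ri|\leq\rho,\ 0\leq j\leq\Lambda\}$ and $K_0:=\{(i,0):|ri|\leq2R\}$ are rectangles in $\square$. An element $(i,j)$ records a source at offset about $ri$ that was on $j$ steps ago. For an interval $J$, the beacon provides the signal
\[
\beta[J]_{p,c}:=\sat\big(\mu_{p,c}\cap\{(i,j):ri\in J\}\big).
\]
We call $\beta[\Z]$ the \emph{output} of the beacon.

\begin{lemma}[Beacons]\label{L:beacon}
\textup{(i)} Let $X$ be sound. Assume that $\beta[J]_{p,c}$ is on at $(x,t)$ and that there is no error within $(3\rho,(\Lambda+1)U)$ of this point. Then $\sigma_{p,c+x-x_0}$ is on at some $(x_0,t_0)$ with $t-\Lambda U\leq t_0\leq t$ and $\dist(x_0-x,J\cap[-\rho,\rho])\leq3R$.

\textup{(ii)} Let $Y$ be $L$-complete. Consider a tube of working points with centres $x_0,\dots,x_j$, where $j\leq\Lambda$ and all centres are within $\rho/2$ of $x_0$. If $\sigma$ shows $z$ on the first interval, then $\beta[J]$ shows $z$ at each site $x$ of the last interval for which $x_0-x+[-R,R]\subset J$.
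\end{lemma}

\begin{proof}
Call $x+ri$ the \emph{target} of an element $(i,j)$ held at $x$. A read increases $j$ by one and moves the target to the left by an amount in $[0,r)$. Note that $\Lambda r\leq R$.

For (i), follow an element backwards through the reads. Outside the errors it lies in $K$, so it is held within $\rho$ of its target. The chain therefore stays in the error-free region and ends in $K_0$, at a source, after at most $\Lambda$ reads. The residue of $x+c$ is constant along the chain, and the target moves by at most $R$.

For (ii), induction on $j$ shows that at each site $x$ of the $j$-th interval, $\mu_{p,z-x}$ contains every element $(i,j)$ whose target lies in $[x_0-R,x_0+R-jr]$. There is at least one such element.
\end{proof}

\section{Self-simulating programs}\label{S:sim}

We define the program $P=P_k$ in terms of $P'=P_{k+1}$, assuming that $P'$ has at most $(G')^{1/10}$ gates and inputs. Lemma~\ref{L:exist} below says that this can be done for all $k$ at once.

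\subsection{Nodes}

The square $\square'$ is a disjoint union of at most $G^{0.34}$ translates $o+\square$. We call the sets $V^o:=(V-o)\cap\square$ the \emph{pieces} of a value $V\subset\square'$. Unions and intersections act piece by piece, and
\begin{equation}\label{pieces}
(S_wV)^o=\bigcup_{\tilde o}S_{w+\tilde o-o}V^{\tilde o},\qquad(\sat V)^o=\bigcup_{\tilde o}\sat V^{\tilde o}.
\end{equation}

A \emph{node} at a site $y$ is meant to evaluate the circuit of $P'$ once. It consists of \emph{cells} $g=1,\dots,N$. Cell $g$ occupies the interval $y+gGR+[-2R,2R]$ and holds a subset $V(y,g)$ of $\square$. It has a \emph{window} $J_g\subset\Z$ and \emph{links} $\psi_i(g,\tilde g,d)$, where $i=1,2$, $\tilde g$ is a cell, and $d\in\Z$. Each link is a shift, the map $\sat$, or the zero map $V\mapsto\emptyset$, and it is zero unless $d\in J_g$. The intended relation is
\[
V(y,g)=\bigcap_{i=1,2}\ \bigcup_{\tilde g,d}\psi_i(g,\tilde g,d)\big(V(y+d,\tilde g)\big).
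\]
Thus a cell can form an intersection or, using the same links for $i=1,2$, a union. There are three kinds of cells.
\begin{itemize}
\item There is a \emph{seed cell} for each piece of each input $s^a_{p,c}$ of $P'$. Its window is $\{0\}$ and its links are zero. It will be filled directly.
\item Split $[-2R',2R')$ into $4M$ intervals of $R'/M$ sites, called \emph{slots}. For each variable $v$ of $P'$, each $o$, and each slot $J$, there is a \emph{slot cell} with window $J$. For $d\in J$, its links compute $(S_{w(v,d)}V)^o$ by (\ref{pieces}), where $V$ is the output $v[d]$ of the node at offset $d$.
\item The \emph{inner cells} have window $\{0\}$ and form an acyclic network fed by the seed and slot cells. For each $v$ and $o$, this network first finds the elements that lie in at least $M/2$ of the $4M$ slot cells. Counting the slots one by one, this takes $O(M^2)$ unions and intersections. Using the results as the pieces of $\hat v$, it then evaluates the circuit of $P'$ piece by piece.
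\end{itemize}
The cells holding the pieces of the outputs are called \emph{output cells}. We let $g_F$ be one of those that belong to the flag. In total, $N\leq G^{0.11}G^{0.34}\,O(M^2)\leq G$.

\subsection{The program}\label{S:prog}

Let $f$ be a statement about the offsets $z_1-x,\dots,z_j-x\in[-10W,10W]$, where $j\leq3$. A \emph{test} $[f]$ on signals $\sigma^1,\dots,\sigma^j$ is a circuit with the following properties. It is off if one of the presence bits is off. It is on if each $\sigma^i$ shows $z_i$ and $f$ is true. It is off if each $\sigma^i$ shows at most $z_i$ and $f$ is false.

Let $\talk$ and $\listen$ be the presence bits of the inputs for talk and listen seeds. The program $P$ contains the following beacons.
\begin{center}
\begin{tabular}{llll}
signal&source&radius&lifetime\\\hline
$\sn$&the input for node seeds&$4G^2R$&$4Q$\\
$\st$&the input for talk seeds&$W$&$H$\\
$\sm$&$(\talk\cap\sn_{p,c})_{p,c}$&$W$&$H$\\
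$\beta^a[\,\cdot\,]$&$s^a$, for each rank $a$&$W$&$4Q$
\end{tabular}
\end{center}
In tests, we let $y$, $z$, and $\tilde y$ denote the sites shown by the outputs $\sn$, $\st$, and $\sm$. These are the local node, a talk seed, and the node in which that seed fell. We let $g$ be the cell of $y$ nearest to the current site $x$, and $\tilde g$ the cell of $\tilde y$ nearest to $z$.

\medskip\noindent\textbf{Seeds.} For a rank $a$ of level $k+1$, put
\begin{equation}\label{abar}
(\bar a,\Delta):=\begin{cases}(a,0)&\text{if }a\leq\ell^2,\\(\lceil a/2\rceil,100R')&\text{if }a>\ell^2.\end{cases}
\end{equation}
Then $\bar a$ is a rank of level $k$. Seeds of the old ranks will be passed on unchanged, and a seed of a new rank will be the midpoint of two seeds at distance exactly $2\Delta$. With $J:=[-2R',2R']$, define a signal $\se^a$ by
\begin{equation}\label{edef}
\tilde\se_{p,c}:=\beta^{\bar a}[J-\Delta]_{p,c-\Delta}\cap\beta^{\bar a}[J+\Delta]_{p,c+\Delta},\qquad
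\se^a_{p,c}:=\tilde\se_{p,c}\cap\bigcap_{\tilde p}\bigcup_{\tilde c}\tilde\se_{\tilde p,\tilde c}.
\end{equation}
Let $E$ be the union over $a$ of the following tests on $\sn$ and $\se^a$, where $z_a$ is the site shown by $\se^a$:
\[
\big[\,g\text{ is a seed cell of an input }s^a_{p,c}\text{ with }z_a-y\equiv c\ (\mathrm{mod}\ p)\,\big].
\]

\noindent\textbf{Links.} We need a circuit $\Psi_i$ that applies the link $\psi=\psi_i(g,\tilde g,\tilde y-y)$ to a value. A shift $S_w$ is a composition of shifts by distinct vectors $(\pm2^j,0)$ and $(0,\pm2^j)$, with one sign for each coordinate. The intermediate intersections with $\square$ do no harm, since each coordinate moves monotonically. For each of these $O(\ell)$ vectors $\tilde w$ in turn, apply
\[
V\mapsto\big(S_{\tilde w}V\cap[\tilde w\text{ occurs in }\psi]\big)\cup\big(V\cap[\tilde w\text{ does not occur in }\psi]\big).
\]
Intersect the result with $[\psi\text{ is a shift}]$, and take the union with $\sat V\cap[\psi=\sat]$, where $V$ is the original value. This defines $\Psi_i(V)$. It contains $\psi(V)$ if $\sn,\st,\sm$ show $y,z,\tilde y$, and it is contained in $\psi(V)$ if they show at most these sites.

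\medskip\noindent\textbf{Data.} There are two \emph{accumulators} $\alpha_1,\alpha_2$, whose intersection is the content of a cell, and a \emph{bus} $Z$. For these variables, and for $F$, we take $v[d]=v$ and $w(v,d)=0$. The outputs are
\begin{align}
Z&:=\st^\circ\cap\big(\hat Z\cup(\talk\cap\hat\alpha_1\cap\hat\alpha_2)\big),\label{bus}\\
\alpha_i&:=[x\text{ lies in a cell of }y]\cap(\hat\alpha_i\cup E\cup B_i),\label{acc}
\end{align}
where
\begin{equation}\label{Bdef}
B_i:=\listen\cap[\dist(z-y,J_g)\leq2G^2R]\cap\Psi_i(Z).
\end{equation}
The test in (\ref{acc}) uses only $\sn$, and the displayed test in (\ref{Bdef}) uses only $\sn$ and $\st$. Since the latter does not use $\sm$, a corrupted sender cannot misreport its rough location.

\medskip\noindent\textbf{The flag.} Finally, $F$ is the output of a beacon of radius $W$ and lifetime $4Q$ that has only the component $p=1$. Its source is
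\begin{equation}\label{flag}
[x\text{ lies in cell }g_F\text{ of }y]\cap\sat(\hat\alpha_1\cap\hat\alpha_2).
\end{equation}

\begin{lemma}[Existence of the programs]\label{L:exist}
There are programs $(P_k)_{k\geq0}$ such that each $P_k$ has at most $G_k^{1/10}$ gates and inputs and is related to $P_{k+1}$ as described above.
\end{lemma}

The proof is given in the appendix.

\subsection{Renormalisation of the environment}

Fix an environment of level $k$. Two possible seeds of the same rank are \emph{distinct} if their sites differ or their times differ by more than $20\ell U$. A \emph{fault} is any of the following:
\begin{itemize}
\item[(F1)] a point of an error;
\item[(F2)] a possible node seed within $(G^3R,20QU)$ of a distinct one;
\item[(F3)] a possible listen seed within $(10W,10HU)$ of an error, or of each of two distinct possible talk seeds.
\end{itemize}
We divide the last quarter of each epoch into $2G$ equal \emph{periods}. The \emph{neighbourhood} $\Ni$ of a box of level $k+1$ consists of the points within $(\ell R',\ell U')$ of it. We declare the box to be an error of level $k+1$ unless the following conditions hold.
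\begin{itemize}
\item[(R1)] The errors of level $k$ that meet $\Ni$ lie in one rectangle of $GR$ sites and $G$ steps.
\item[(R2)] The faults in $\Ni$ lie in at most $M/20$ vertical strips of width $R'/M$.
\item[(R3)] In $\Ni$, each interval of $R'/M$ sites has a sure node seed in the second quarter of each epoch.
\item[(R4)] For each period and each two sites $x,\tilde x$ in $\Ni$, there is a step $n$ such that $n$ and $n+H+3$ belong to the period, there is a sure talk seed within $R$ of $\tilde x$ at step $n$, and there is a sure listen seed within $R$ of $x$ at step $n+H$.
\end{itemize}

Let $a$ be a rank of level $k+1$, and let $\bar a,\Delta$ be as in (\ref{abar}). We let $(z,m)$ be a sure seed of rank $a$ if both sites $z\pm\Delta$ have a sure seed of rank $\bar a$ in the second quarter of epoch $m$, and the neighbourhood of the box of $(z,m)$ meets no error of level $k$.

Call a point $(z,t)$ \emph{suspect} if the sites of the possible seeds of rank $\bar a$ within $(5R',5QU)$ of it include $z$, or are at least two in number. We let $(z,t)$ be a possible seed of rank $a$ if both points $(z\pm\Delta,t)$ are suspect, or if the neighbourhood of its box meets an error of level $k$.

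\begin{proposition}[Good environments]\label{P:env}
If the environment of level $k$ is good, then so is that of level $k+1$. Moreover, a given neighbourhood contains a fault with probability $\lesssim G^{-1}$.
\end{proposition}

\begin{proof}
Property (E1) is clear from the definitions. In the estimates below we work in $\Ni$ enlarged by a factor two, which contains $\lesssim G^{160}$ boxes of level $k$.

\emph{Faults.} Two distinct seeds either lie in boxes that are far apart, and hence independent, or are covered by (E4). The expected number of boxes with a fault (F2) is therefore
\[
\lesssim G^{160}\big(G^{-157\cdot3/2}+G^{153}G^{-2\cdot157}\big)\lesssim G^{-1}.
\]
Call a possible talk seed a \emph{clash} if there is a distinct one within $(20W,20HU)$. The expected number of boxes with a clash is
\[
\lesssim G^{160}\big(G^{-109\cdot3/2}+G^{21}G^{-2\cdot109}\big)\lesssim G^{-3}.
\]
A fault (F3) requires a clash or an error. Together with (E2), this proves the last claim.

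\emph{Errors.} If (R1) fails, then there are two errors that are far apart. This has probability $\lesssim G^{320}2^{-2\ell^3}$.

For (R2), divide space into strips of width $R'/M$ and time into rows of height $100HU$, and put $j:=\lfloor\sqrt M/10\rfloor$. Consider three families of events: that a strip contains a fault (F2); that a row contains a clash; and, for a fixed row, that its intersection with a strip contains a possible listen seed. In each family the probabilities sum to at most $1/2$. For the third family, the sum is $\lesssim G^{21}G^{-23}$. In each family the even-numbered events are independent, and so are the odd-numbered ones. More than $j$ events of a family thus occur with probability at most $2\cdot2^{-j/2}$, and we can take a union bound over the $G^{O(1)}$ rows. Suppose that none of these exceptions occurs and that no two errors are far apart. Then the faults (F3) lie in at most $3(j+2)$ rows, and all faults lie in at most $2+j+3(j+2)j\leq M/20$ strips.

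For a given interval and epoch in (R3), there are at least $G^{159.8}$ boxes that are pairwise far apart, each of which succeeds with probability at least $G^{-159}$. For given sites and a given period in (R4), try steps $n$ at spacing $2H$. There are at least $G^{137}$ trials. All boxes involved are far apart, so the trials are independent and succeed with probability at least $G^{-111}G^{-25}$. By (\ref{scales}), there are $G^{O(1)}$ requirements in all.

Thus (R2), (R3), or (R4) fails while no two errors are far apart with probability at most $\exp(-G^{1/30})$. Since $(\ell')^3\leq1.01\ell^3$, we obtain (E2).

\emph{Seeds.} A neighbourhood meets an error of level $k$ with probability at most $2^{-\ell^3/2}$. This is negligible compared with all the bounds required in (E3) and (E4), which are at least $2^{-O(\ell^2)}$, so we may ignore it. Put $\varphi:=G^{160}q(\bar a)u(\bar a)$. For the upper bounds we may assume $\varphi\leq1$: this is automatic if $a>\ell^2$, and otherwise $\varphi\leq q'(a)u'(a)$.

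A box of level $k+1$ contains a suspect point with probability $\lesssim\varphi$. If two such boxes contain suspect points at different sites, then there are possible seeds of rank $\bar a$ at two different sites, each within $(5R',5QU)$ of one of the boxes. This has probability
\begin{equation}\label{pair}
\lesssim G^{160}\big(q(\bar a)u(\bar a)\big)^{3/2}+\varphi^2\leq2\varphi^{3/2}.
\end{equation}

Suppose that $a\leq\ell^2$. Then $\varphi=q'(a)u(a)$. The second quarter of a box of level $k+1$ contains $\gtrsim G^{160}$ independent boxes of level $k$, so it contains a sure seed with probability $\gtrsim q'(a)/u(a)$. The ratio $u'(a)/u(a)\geq2^{\sqrt\ell}$ absorbs the implicit factors, and (E3) and (E4) follow.

Suppose that $a>\ell^2$. Now $u'(a)/u(a)\geq2^{\ell^{3/2}}$ absorbs any factor $2^{O(\ell)}$, so we may fix the sites of the seeds. Suspicion at sites that are $\Delta$ or more apart is independent. A given site therefore has a possible seed in a given epoch with probability $\lesssim\varphi^2\leq2^{O(\ell)}q'(a)u(a)$.

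Next consider two sites $z<\tilde z$. If $\tilde z-z\leq\Delta$, apply (\ref{pair}) to the independent pairs $\{z-\Delta,\tilde z-\Delta\}$ and $\{z+\Delta,\tilde z+\Delta\}$. Otherwise, use the three independent sites $z-\Delta$, $z+\Delta$, and $\tilde z+\Delta$. In both cases the probability is $\lesssim\varphi^3$, which gives (E4).

Finally, in some residue class modulo $R$, each site has a sure seed of rank $\bar a$ at a given step with probability at least $q(\bar a)/(Ru(\bar a))$. Since $R$ divides $\Delta$, both sites $z\pm\Delta$ have one, for $z$ in this class, with probability at least $2^{-O(\ell)}q'(a)/u(a)$. This completes (E3).
\end{proof}

\subsection{Sound fields}

The next two propositions are deterministic.

\begin{proposition}[Soundness passes to the next level]\label{P:sound}
For each sound field $X$ for $P$, there is a sound field $X'$ for $P'$ with the following property. If $X_F(x,t)\neq\emptyset$ and the box of level $k+1$ containing $(x,t)$ has no fault in its neighbourhood, then $X'_F(y,s)\neq\emptyset$ for some $(y,s)$ with $|y-x|\leq2W$ and $t-5QU\leq s\leq t-\tau$.
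\end{proposition}

\begin{proof}
In this proof, all seeds are possible seeds and all evaluations are upper evaluations.

\emph{Step 1: clean nodes.} Call a node seed $(y,s)$ \emph{clean} if there is no fault within $(G^3R,20QU)$ of it. Its \emph{zone} is the set of points within $(G^3R/2,10QU)$ of it. By Lemma~\ref{L:beacon}(i), a component of $\sn$ that is on in the zone comes from a node seed within $(5G^2R,5QU)$. That seed is not distinct from $(y,s)$, since $(y,s)$ is not a fault. In the zone, therefore, $\sn$ shows at most $y$, and it is off at times more than $5QU$ from $s$. By (\ref{acc}), the accumulators are empty in the zone, except in the cells of $y$ at times within $5QU$ of $s$.

Let $V^{y,s}_i(g,t)$ be the union of $X_{\alpha_i}(x,t_1)$ over all $x$ in cell $g$ of $y$ and all $t_1\leq t$ with $|t_1-s|\leq5QU$. Put $V^{y,s}:=V^{y,s}_1\cap V^{y,s}_2$. As $g$ runs over the output cells of a variable $v$, the sets $V^{y,s}(g,t)$ are the pieces of a subset of $\square'$. We define $X'_v(y,t)$ as the union of these subsets over all clean $(y,s)$ with $|t-s|\leq20QU$. It is empty for $t<0$.

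Follow an element of $V^{y,s}_i(g,t)$ backwards through the reads $\hat\alpha_i$. It cannot leave its cell, since the gaps between cells are wider than $2R$, and each read goes back in time by at least $\tau$. It therefore belongs to $E$ or to $B_i$ at some point
\begin{equation}\label{write}
(x_1,t_1)\quad\text{with $x_1$ in cell $g$ of $y$,}\quad t_1\leq t,\quad|t_1-s|\leq5QU.
\end{equation}

\emph{Step 2: the bus.} Suppose that $B_i\neq\emptyset$ at such a point. Then there is a listen seed within $(\ell R,U)$, and it is not a fault. Within $(10W,10HU)$ of this seed there are thus no errors and no two distinct talk seeds. Since $\st^\circ$ is on, Lemma~\ref{L:beacon}(i) gives a talk seed $(z,s_1)$ within $(2W,2HU)$ of $(x_1,t_1)$.

The same lemma applies at all points within $(3W,3HU)$ of $(z,s_1)$. At these points $\st$ shows at most $z$, and it is off unless the point is within $(2W,2HU)$ of $(z,s_1)$. We can thus follow each element of $Z$ backwards through (\ref{bus}) without leaving this region, until it lies in $\talk\cap\hat\alpha_1\cap\hat\alpha_2$. Likewise, each component of $\sm$ that is on at $(x_1,t_1)$ comes from a component of $\sn$ at a point where $\talk$ is on. All these source points, and the points from which they read, lie in the set $\mathcal T$ of points within $(2\ell R,30\ell U)$ of $(z,s_1)$.

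Suppose that $\mathcal T$ lies in the zone of a clean seed $(\tilde y,\tilde s)$. It meets at most one cell of $\tilde y$, namely the cell $\tilde g$ nearest to $z$. At $(x_1,t_1)$, the signal $\sm$ then shows at most $\tilde y$, and $Z\subset V^{\tilde y,\tilde s}(\tilde g,t_1-\tau)$. Hence
\begin{equation}\label{Bbound}
B_i\subset\psi_i(g,\tilde g,\tilde y-y)\big(V^{\tilde y,\tilde s}(\tilde g,t_1-\tau)\big).
\end{equation}

Whether or not this supposition holds, the test in (\ref{Bdef}) gives $\dist(z-y,J_g)\leq2G^2R$. If $J_g=\{0\}$, then $\mathcal T$ lies in the zone of $(y,s)$, so (\ref{Bbound}) holds with $(\tilde y,\tilde s)=(y,s)$. Call a slot $J$ \emph{spoilt} if there is a fault within $(3G^3R,50QU)$ of $(y+J)\times\{s\}$. If $J_g$ is a slot that is not spoilt, then (\ref{Bbound}) holds too. Indeed, $Z\neq\emptyset$ forces $\sn^\circ$ to be on somewhere in $\mathcal T$. Lemma~\ref{L:beacon}(i) then gives a node seed within $(5G^2R,5QU)$ of that point, which is clean and has $\mathcal T$ in its zone.

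\emph{Step 3: seed cells.} Suppose that $E$ is on at the point (\ref{write}). Then $g$ is a seed cell of some input $s^a_{p,c}$, and the test for this rank $a$ is on. (In the appendix we make sure that the other tests are off, whatever their second signal is.) We claim that this input of $P'$ is on at $(y,t)$ if $|t-s|\leq20QU$. Since $t-U'\leq t_1\leq t$, it suffices to find a seed $(z,t_1)$ of rank $a$ and level $k+1$ with $|z-x_1|\leq3R'$ and $z-y\equiv c\pmod p$.

If there is an error within $(3W,5QU)$ of $(x_1,t_1)$, then all points of its box of level $k+1$ are such seeds, apart from the congruence, and every residue occurs. Otherwise, Lemma~\ref{L:beacon}(i) traces the components of $\beta^{\bar a}[J\pm\Delta]$ in (\ref{edef}) back to seeds of rank $\bar a$. Their sites form nonempty sets $C_\pm$ within $2R'+2\ell R$ of $x_1\pm\Delta$.

If both sets have at least two elements, then $(z,t_1)$ is a seed for all $|z-x_1|\leq R'$, and again every residue occurs. If not, say $C_-=\{z-\Delta\}$. Then $\se^a$ shows at most $z$, so the test gives $z-y\equiv c\pmod p$. Either $C_+$ has at least two elements, or the last factor in (\ref{edef}) forces $C_+=\{z+\Delta\}$. In both cases the points $(z\pm\Delta,t_1)$ are suspect. This proves the claim.

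\emph{Step 4: conclusion.} Let $(y,t)$ lie outside the errors of level $k+1$, and let $(y,s)$ be clean with $|t-s|\leq20QU$. We compare the sets $V^{y,s}(g,t)$ with the upper evaluation of $P'$ at $(y,t)$. By Step~3, a seed cell is empty unless its input is on. By (\ref{Bbound}), a slot cell whose slot is not spoilt is contained in the corresponding piece of the read (\ref{upper}) for $X'$. By (R2), at most $3M/20<M/2$ slots are spoilt. An element that lies in $M/2$ slot cells therefore belongs to that read. Applying (\ref{Bbound}) to the inner cells in turn, we find that the output cells are contained in the pieces of the outputs of $P'$. Hence $X'$ is sound.

For the last assertion, Lemma~\ref{L:beacon}(i) gives a point $(x_0,t_0)$ within $(W+3R,4QU)$ of $(x,t)$, with $t_0\leq t$, where (\ref{flag}) is on. As there are no faults nearby, $x_0$ lies in cell $g_F$ of a clean seed $(y,s)$ with $|t_0-s|\leq5QU$, and $V^{y,s}(g_F,t_0-\tau)\neq\emptyset$. Thus $X'_F(y,t_0-\tau)\neq\emptyset$.
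\end{proof}

\subsection{Complete fields}

\begin{proposition}[Completeness passes to the next level]\label{P:compl}
Let $Y$ be $L$-complete for $P$, and put $L':=L-\ell R'$. Then there is an $L'$-complete field $Y'$ for $P'$ with the following property. If $(x,m)$ is working for $Y'$ and the neighbourhood of its box meets no error of level $k$, then $Y_F(x,n)=\square$ for all steps $n$ of epoch $m+1$.
\end{proposition}

\begin{proof}
In this proof, all seeds are sure seeds and all evaluations are lower evaluations.

\emph{Step 1: definition of $Y'$.} Call a node seed $(y,n)$ in the second quarter of epoch $m$ \emph{selected} if there is no error within distance $G^3R$ of $y$ during the epochs $m-1,\dots,m+5$. Its \emph{column} consists of the sites within $2G^2R$ of $y$. It is \emph{intact} if its column is licensed from step $n$ until the end of the first quarter of epoch $m+1$. A cell \emph{holds} an element at a given step if both accumulators contain that element at all sites of the cell.

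If $y$ has no selected seed in epoch $m$, put $Y'_v(y,m):=\square'$. If it has one that is not intact, put $Y'_v(y,m):=\emptyset$. Otherwise, let the pieces of $Y'_v(y,m)$ be the sets held by the output cells of $v$ at the last step of epoch $m$. Clearly $Y'_v(y,m)=\square'$ for $|y|\leq L'$ and $m\leq-2$.

Suppose that the column of a selected seed $(y,n)$ is working from step $n$ to some step $n_1\leq n+4Q$. By Lemma~\ref{L:beacon}(ii), $\sn$ shows $y$ in all cells of $y$ from step $n+H$ to step $n_1$. During this time, (\ref{acc}) gives the following \emph{persistence} property: an element that belongs to $\alpha_i$ on a subinterval of length $R$ of a cell fills that cell within three steps, and stays there.

From now on, fix a point $(y,m)$ that is working for $Y'$. Its box satisfies (R1)--(R4). Let the \emph{burst} be the smallest rectangle containing the errors in (R1). Let the \emph{scar} be the burst, widened by $R$ on both sides and prolonged by $H$ steps. The scar does not meet the column of a selected seed during the epoch of that seed or the next three. By (R1) and (R3), for all but at most three slots $J$, the set $y+J$ has a selected seed in epoch $m-1$.

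\emph{Step 2: the licence.} We claim that outside the scar,
\begin{equation}\label{flood}
\text{all $(x,n)$ with $|x-y|\leq W/3$ and $(m+\tfrac14)Q\leq n<(m+2)Q$ are working and have }Y_F=\square.
\end{equation}
Since $(y,m)$ is licensed, some site $y_0$ within $2R'$ of $y$ has a selected seed in epoch $m-1$ and satisfies $Y'_F(y_0,m-1)=\square'$. This seed is intact. At step $mQ$, therefore, its cell $g_F$ is working and the source (\ref{flag}) is on there. Let $x_0$ be the centre of this cell.

Consider a tube that starts at $(x_0,mQ)$, lasts at most $4Q$ steps, has its centres within $W/2$ of $x_0$, and avoids the errors. By induction along the tube, its points are working and have $Y_F=\square$. Indeed, the flag on one interval licenses the next interval, to which Lemma~\ref{L:beacon}(ii) then applies.

It remains to reach $(x,n)$ by such a tube. The column of $y_0$ is free of errors, and a tube can move from $x_0$ to $x$ in $H$ steps. If the burst occupies none of the steps $n-H,\dots,n$, we wait at $x_0$ and move during these steps. Otherwise $x$ is more than $R$ away from the sites of the burst, since $(x,n)$ is outside the scar. In that case we move to $x$ just before the burst begins, and wait there. This proves (\ref{flood}), and with it the last assertion of the proposition.

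By (\ref{flood}), each selected seed at $y$ in epoch $m$ is intact. Moreover, the intact selected seeds of epoch $m-1$ within $2R'$ of $y$ have working columns until the end of epoch $m$. By persistence, their cells keep what they hold.

\emph{Step 3: the computation.} We may assume that $y$ has a selected seed in epoch $m$, since otherwise $Y'(y,m)$ is full. Suppose that an input $s^a_{p,c}$ of $P'$ is on at $(y,m)$, because of a seed $(z,m)$. Then there are no errors nearby. By (\ref{flood}), there are working tubes from the seeds of rank $\bar a$ at $z\pm\Delta$ to each cell of $y$. By Lemma~\ref{L:beacon}(ii), $\se^a$ shows $z$ in these cells during the second half of the third quarter. Hence the seed cells of this input hold $\square$ throughout the last quarter.

Consider a period of epoch $m$ that shares no step with the scar. Let $\tilde y$ be either $y$ or the site of one of the intact seeds just mentioned, and suppose that its cell $\tilde g$ holds a set $V$ just before the period. We show that for each cell $g$ of $y$, by the end of the period,
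\begin{equation}\label{transfer}
\alpha_i\supset\psi_i(g,\tilde g,\tilde y-y)(V)\quad\text{on the whole of cell }g\qquad(i=1,2).
\end{equation}
We may assume that $\tilde y-y\in J_g$. Apply (R4) to the centres of the two cells, and join the talk seed $z$ to the listen seed by a tube of $H$ steps. This tube is working by (\ref{flood}). Its first interval lies in cell $\tilde g$, and there $\talk$ is on, $\sn$ shows $\tilde y$, and $\hat\alpha_1\cap\hat\alpha_2\supset V$. Along the tube, therefore, $\st$ shows $z$, $\sm$ shows $\tilde y$, and $Z\supset V$ by (\ref{bus}). Its last interval lies in cell $g$, and there $\listen$ is on and $\sn$ shows $y$. So $B_i\supset\psi_i(g,\tilde g,\tilde y-y)(V)$ on that interval, and persistence gives (\ref{transfer}).

Now let an element belong to the read (\ref{lower}) for $Y'$ at $(y,m)$, because of an interval $I$. This interval contains at least $M-1$ slots. For at least $M-4$ of them, there is an offset $d$ in the slot such that $y+d$ has a selected seed in epoch $m-1$. The element lies in $S_{w(v,d)}Y'_{v[d]}(y+d,m-1)$, so in particular that seed is intact. By (\ref{transfer}), after one period the element is held, in the appropriate piece, by at least $M-4\geq M/2$ slot cells.

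Each further period evaluates another layer of inner cells. There are at least $2G-2>N$ periods that avoid the scar. At the end of the epoch, the output cells therefore hold the pieces of the outputs of $P'$, and $Y'$ is $L'$-complete.
\end{proof}

\section{The spin system}\label{S:spin}

\subsection{The birth rule}

In this subsection and the next, all quantities are those of level $0$. Put
\[
\lambda:=\ell^{-2},\qquad\gamma:=\lambda^2e^{-2T}/10,\qquad\tau:=\gamma/10.
\]
Since $T=\sqrt\ell$, we have $\gamma=G^{-o(1)}$. Where births are allowed, the configuration will be close to a product measure of density $1/2$. Information is stored by raising the density slightly on sparse sets of sites.

A \emph{bit} is a pair consisting of a variable of $P_0$ and an element of $\square$. An assignment of values to the variables is thus a set of bits. There are at most $G^{341}$ bits, and we fix one bit $e_F$ of the flag.

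Choose a Sidon set $\Sigma\subset[1,G^{1100}]$, that is, a set whose nonzero differences are all different, and partition it into sets $D_e$ of $G$ elements, one for each bit $e$. This is possible since the greedy algorithm finds a Sidon set of size $n$ in $[1,n^3]$. A translate of $\Sigma$ or $-\Sigma$, other than $\Sigma$ itself, meets $\Sigma$ in at most two points. Let $\Sigma_a$ consist of the $a$ smallest elements of $\Sigma$, and put $\Sigma_*:=\Sigma_{500\ell}$.

Given a configuration $\eta$, we say that $e$ is \emph{visible} at $y$ if
\[
|\eta\cap(y+D_e)|>(\tfrac12+\gamma)G.
\]
Let $V_v(y)$ be the value formed by the bits of $v$ that are visible at $y$. Evaluate the circuit of $P_0$ with $\hat v:=\bigcup_{|d|\leq2R}S_{w(v,d)}V_{v[d]}(y+d)$, turning $s^a_{p,c}$ on if $z+\Sigma_a\subset\eta$ for some $z$ with $|z-y|\leq R$ and $z-y\equiv c\pmod p$. Let $O(y,\eta)$ be the resulting set of output bits if $y+\Sigma_*\subset\eta$, and let it be empty otherwise.

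A site $x$ is \emph{fertile} if $e_F$ is visible at some $y$ with $|y-x|\leq5R$. It is \emph{boosted} if $x\in y+D_e$ for some $y$ and some $e\in O(y,\eta)$. To obtain symmetry, we also call $x$ fertile, respectively boosted, if $-x$ satisfies the condition just stated in the configuration $-\eta$. We define
\begin{equation}\label{bdef}
b(\eta):=1_{\{0\text{ is fertile}\}}\big(1+\lambda1_{\{0\text{ is boosted}\}}\big).
\end{equation}
Since circuits are monotone, $b$ is a symmetric birth rule.

We use a graphical representation with independent Poisson marks on $\{x\}\times\R$ for each site $x$. \emph{Death marks} have rate $1$ and empty the site. \emph{Birth marks} have rate $1$ and fill the site if it is fertile. \emph{Bonus marks} have rate $\lambda$ and fill the site if it is fertile and boosted. \emph{Exceptional marks} have rate $2\varepsilon$. After independent thinning, they provide the spontaneous births at rate $h\leq\varepsilon$ and the additional deaths at rate $\delta-1\leq\varepsilon$.

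\subsection{Comparison with the first program}

We need three auxiliary processes, in each of which the sites evolve independently. Let $I_n:=[(n+1)T-\lambda,(n+1)T]$.
\begin{itemize}
\item A site belongs to $\xi^+_t$ unless it has a death mark in $[t-U,t]$ that is followed by no birth or bonus mark up to time $t$.
\item The process $\xi^n$ starts empty at time $nT$. Each birth mark fills its site and each death mark empties it.
\item The process $\zeta^n$ is defined like $\xi^n$, except that bonus marks during $I_n$ also fill their site.
\end{itemize}
We let $(z,t)$ be a possible seed of rank $a$ if $z+\Sigma_a\subset\xi^+_t$, and $(z,n)$ a sure seed if $z+\Sigma_a\subset\xi^n_t$ for all $t\in I_n$. A site $y$ is \emph{active} in step $n$ if $y+\Sigma_*\subset\xi^n_t$ for all $t\in I_n$. A site is \emph{quiet} at time $t$ if its last birth or death mark in $[t-U,t]$ exists and is a death mark, and it has no bonus mark in $[t-\tau,t]$.

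A box in step $n$ is an error unless the following conditions hold for all $y$ within $10R$ of it, all bits $e$, and all $t\in[nT,(n+1)T]$.
\begin{itemize}
\item[(a)] There is no exceptional mark within $(20R,2U)$ of the box.
\item[(b)] Some site of $[y,y+R]$ is active in step $n-1$.
\item[(c)] The bit $e$ is visible at $y$ in the configuration $\zeta^{n-1}_t$.
\item[(d)] At most $(1+\gamma)G/2$ sites of $y+D_e$ are not quiet at time $t$.
\item[(e)] There are at most $\sqrt G$ pairs $(\tilde y,\pm)$ such that $\tilde y\pm\Sigma$ meets $y+D_e$ and $\tilde y\pm\Sigma_*\subset\xi^+_s$ for some $s\in[t-U,t]$.
\end{itemize}

\begin{lemma}[The initial environment]\label{L:env0}
This environment is good if $\varepsilon>0$ is small enough.
\end{lemma}

\begin{proof}
Property (E1) is clear. A site belongs to $\xi^+$ at some time in a given interval of length $\lambda$ with probability at most $\frac12+2\lambda$. Since $\lambda a\leq1$, a box contains a possible seed with probability $O(q(a)/\lambda)$. Two different translates of $\Sigma_a$ cover at least $2a-2$ sites, so the probability in (E4) is $O((q(a)/\lambda)^2)$. A given pair $(z,n)$ is a sure seed with probability at least
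\[
\big(\tfrac12e^{-\lambda}(1-e^{-2(T-\lambda)})\big)^a\geq\tfrac13\,2^{-a},
\]
and a box has at least $R/a^2$ sites $z$ for which the sets $z+\Sigma_a$ are disjoint. Since $u(a)\geq2^{\sqrt\ell}$, we obtain (E3) and (E4).

The same lower bound shows that (b) fails with probability at most $\exp(-G)$. For (c), note that a site belongs to $\zeta^{n-1}_{nT}$ with probability at least $\frac12+\lambda^2/3$. The gain over $\xi^{n-1}$ comes from the event that it is empty at the start of $I_{n-1}$ and has a bonus mark, but no other mark, during $I_{n-1}$. The excess over $\frac12$ then decays at rate $2$, so it is at least $3\gamma$ during step $n$.

Cut step $n$ into intervals of length at most $\gamma/100$. For a given interval, a site belongs to $\zeta^{n-1}$ throughout with probability at least $\frac12+2\gamma$. Since $e^{-2U}=o(\gamma)$, it fails to be quiet at some time of the interval with probability at most $\frac12+\gamma/4$. Hoeffding's inequality and a union bound show that (c) or (d) fails with probability at most $G^{O(1)}\exp(-\gamma^2G/8)$.

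In (e), there are at most $2G^{343}$ candidate pairs for given $y$ and $e$. Each satisfies the inclusion at some relevant time with probability $\lesssim G^{-500}$. Each set $\tilde y\pm\Sigma_*$ meets $O(\ell^2)$ others, so among $\sqrt G$ of them at least $G^{1/3}$ are disjoint. A union bound shows that (e) fails with probability at most $\exp(-G^{1/3})$. Finally, (a) fails with probability tending to zero as $\varepsilon\downarrow0$. This proves (E2).
\end{proof}

We fix such an $\varepsilon\leq1/100$. Proposition~\ref{P:env} then gives good environments at all levels. From now on, $h\in[0,\varepsilon]$ and $\delta\in[1,1+\varepsilon]$.

\begin{lemma}[Upper comparison]\label{L:up}
Let $\eta_t=\emptyset$ for $t\leq0$. Then $X(y,t):=O(y,\eta_t)$ is a sound field. If $e_F$ is visible at a point $(y,t)$ outside the errors, then $X_F(y,s)\neq\emptyset$ for some $s\in[t-U,t]$.
\end{lemma}

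\begin{proof}
Consider a box that is not an error, a time $t$ in it, and a site $y$ within $10R$ of it. By (a), we have $\eta_s\subset\xi^+_s$ near the box for $s\in[t-U,t]$. In particular, the seed inputs used in $O$ are bounded by those of the upper evaluation. It therefore suffices to show that a bit $e$ that is visible at $(y,t)$ belongs to $X(y,s)$ for some $s\in[t-U,t-\tau]$.

Suppose that it does not. A site of $y+D_e$ that is both occupied and quiet was filled by a bonus mark during $(t-U,t-\tau)$. It was then boosted by a pair $(\tilde y,\pm)\neq(y,+)$, which is counted in (e). Each such pair accounts for at most two sites. By (d), at most $(1+\gamma)G/2+2\sqrt G\leq(\frac12+\gamma)G$ sites of $y+D_e$ are occupied, a contradiction.
\end{proof}

\begin{lemma}[Lower comparison]\label{L:low}
Let $\eta_0\supset[-L-10R,L+10R]$. Then there is an $L$-complete field $Y$ such that for each working point $(x,n)$ with $n\geq0$, the site $x$ is fertile throughout step $n$.
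\end{lemma}

\begin{proof}
Let $Y(y,n)$ contain all bits if $n<0$ or if $y$ is not active in step $n$. Otherwise, put $Y(y,n):=\bigcap_{t\in I_n}O(y,\eta_t)$ if all sites of $y+\Sigma$ are fertile throughout step $n$, and $Y(y,n):=\emptyset$ if not.

Let $(x,n)$ be working, with $n\geq0$. Suppose that $|y-x|\leq2R$, that $y$ is active in step $n-1$, and that $e\in Y(y,n-1)$. Then $\eta_{nT}\supset\zeta^{n-1}_{nT}$ on $y+D_e$. This follows from (a) and the definitions if $n\geq1$, and from the initial state if $n=0$. As long as the sites of $y+D_e$ remain fertile during step $n$, the inclusion persists, and so $e$ remains visible at $y$ by (c).

Since $(x,n)$ is licensed, (b) provides such a site $y_0$ with $e=e_F$. While $e_F$ is visible at $y_0$, the sites of $y_0+D_{e_F}$ are fertile. Induction over the marks at these sites shows that $e_F$ is visible at $y_0$ throughout step $n$. Hence all sites within $5R$ of $y_0$ are fertile throughout step $n$. These include $x$ and all sets $y+\Sigma$ with $|y-x|\leq2R$.

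By (b), each interval $x+I$ in (\ref{lower}) contains a site that is active in step $n-1$. The reads used in $O(x,\eta_t)$ therefore contain those of the lower evaluation. Moreover, $\eta_t\supset\xi^n_t$ on the sets $y+\Sigma$ above. During $I_n$, the sure seeds within $R$ of $x$ are thus present in $\eta_t$, and so is $x+\Sigma_*$ if $x$ is active. It follows that $Y(x,n)$ contains the outputs of the lower evaluation.
\end{proof}

\subsection{Survival}

\begin{proposition}[Long intervals live long]\label{P:surv}
For each $k\geq1$, if $\eta_0\supset[-3\ell_kR_k,3\ell_kR_k]$, then $\P[0\in\eta_{T_k}]\geq1/3$.
\end{proposition}

\begin{proof}
Lemma~\ref{L:low} and Proposition~\ref{P:compl} give fields $Y^0,\dots,Y^k$ for $P_0,\dots,P_k$, each of which is $L$-complete for some $L\geq2R_k$. Put $t:=T_k-T_0$ and $n_j:=\lfloor t/T_j\rfloor$, so that $n_k=0$. By (E2), with probability at least $0.99$, there is for each $j$ no error of level $j$ within $(2\ell_jR_{j+1},2\ell_jU_{j+1})$ of $(0,t)$. Assume that this is so.

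We claim that for $j<k$, the flag of $Y^j$ is full at all $(x,n)$ with $|x|\leq2R_j$ and $n_j-3\leq n\leq n_j$. These steps lie in the epochs $n_{j+1}-1$ and $n_{j+1}$. By Proposition~\ref{P:compl}, it is enough that the flag of $Y^{j+1}$ be full for $|x|\leq2R_{j+1}$ at the steps $n_{j+1}-3$ and $n_{j+1}-2$. For $j+1=k$, this holds because these steps are $-3$ and $-2$. The claim follows by downward induction.

In particular, $(0,n_0)$ is working for $Y^0$, so the origin is fertile throughout step $n_0$. It is then occupied at time $T_k$ if it belongs to $\xi^{n_0}_{T_k}$, which has probability $(1-e^{-2T_0})/2$. Subtracting $0.01$ leaves more than $1/3$.
\end{proof}

\subsection{Extinction}

Let $\Ui^+_k\subset\R^2$ be the set of points within $(2R_{k+1},2U_{k+1})$ of a box of level $k+1$ whose neighbourhood contains a fault of level $k$. Let $\Ui^-_k$ be the mirror image of the same set constructed from the reflected marks. Put $\Ui_k:=\Ui_k^+\cup\Ui_k^-$ and $\Ui:=\bigcup_{k\geq0}\Ui_k$. By Proposition~\ref{P:env},
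\begin{equation}\label{Uk}
\P\big[\Ui_k\text{ meets a given rectangle of size }R_{k+1}\times T_{k+1}\big]\lesssim G_k^{-1}.
\end{equation}
Call $(y,t)$ \emph{flagged} if $e_F$ is visible at $y$ in $\eta_t$, or at $-y$ in $-\eta_t$.

\begin{lemma}[Flags need faults]\label{L:flag}
For the process started from $\emptyset$, all points within $(10R_0,1)$ of a flagged point belong to $\Ui$.
\end{lemma}

\begin{proof}
By symmetry, we may assume that $e_F$ is visible at $(y,t)$. If this point lies in an error, we are done. Otherwise, Lemma~\ref{L:up} and Proposition~\ref{P:sound} give sound fields $X^0,X^1,\dots$, and the flag of $X^0$ is nonempty at a point within $(0,U_0)$ of $(y,t)$. Apply the last assertion of Proposition~\ref{P:sound} repeatedly. Each application goes back in time by at least $\tau$, and all the fields are empty at negative times. We must therefore be stopped, at some level $k$, by a neighbourhood that contains a fault. Up to then, we have moved by less than $(R_{k+1},U_{k+1})$.
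\end{proof}

\begin{lemma}[Faults do not percolate]\label{L:perc}
Almost surely, all path components of $\Ui$ are bounded.
\end{lemma}

\begin{proof}
Let $d_k$ be the distance given by the norm $|x|/R_k\vee|t|/T_k$. Here we regard boxes as rectangles in $\R^2$. Call a box of level $k$ \emph{crossed} if $\Ui_0\cup\dots\cup\Ui_{k-1}$ contains a path from the box to $d_k$-distance $G_k$. This event is determined by the marks within $d_k$-distance $2G_k$ of the box. We show by induction that its probability is at most $G_k^{-200}$. For $k=0$, it is empty.

For the induction step, tile the plane with squares of side $\lceil G^{1/10}\rceil$ in the distance $d_{k+1}$. Call a square \emph{open} if it, or one of its eight neighbours, meets $\Ui_k$ or a crossed box of level $k$. By (\ref{Uk}), this has probability $\lesssim G^{1/5}(G^{-1}+G^{160}G^{-200})$, and hence at most $G^{-1/2}$. It is determined by the marks in the surrounding block of $5\times5$ squares.

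A path that makes a box of level $k+1$ crossed visits only open squares. It yields a self-avoiding chain of $n:=\lfloor\sqrt G\rfloor$ neighbouring open squares, starting at the box, among which at least $n/25$ are independent. The probability of this is at most $9\cdot8^nG^{-n/50}\leq(G')^{-200}$, which completes the induction.

Suppose that a given point lies in an unbounded path component. Then for each $k$, either its box of level $k$ is crossed, or $\bigcup_{j\geq k}\Ui_j$ comes within $d_k$-distance $G_k+1$ of it. By the above and (\ref{Uk}), the probability of this tends to zero as $k\to\infty$. Each component contains a rational point, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Proposition~\ref{P:surv} gives $\P^\Z[0\in\eta_{T_k}]\geq1/3$ for all $k$, so $\overline\nu[0\in\eta]\geq1/3$.

Let $A$ be finite. Using the same marks, let $\tilde\eta$ be the $(b,\varepsilon,\delta)$-process started from $\emptyset$ at time $0$, and let $\eta$ be the $(b,0,\delta)$-process started from $A$ at time $1$. The event $A\subset\tilde\eta_1$ has positive probability and is independent of $\eta$, so we may condition on it. Then $\eta_t\subset\tilde\eta_t$ for $t\geq1$, and the conclusion of Lemma~\ref{L:flag} applies to the flagged points of $\eta$.

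Follow a flagged point $(y,t)$ of $\eta$ backwards in time, until either time $1$ or the moment at which $y$ became flagged. In the second case, a birth occurred at that moment within $R_0$ of $y$. Since $h=0$, it took place at a fertile site, so some site within $6R_0$ of $y$ was flagged just before. We continue from that site. The process makes finitely many jumps up to time $t$, so we obtain a path in $\Ui$ from $(y,t)$ to one of the finitely many points that are flagged at time $1$.

By Lemma~\ref{L:perc}, the flagged points of $\eta$ almost surely form a bounded set. After some finite time there are therefore no more births, and the remaining particles die.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
Let $A:=[-R_0,R_0]\cap\Z$. The two sites next to an occupied interval that contains $A$ are fertile. Prescribing the births one after another and forbidding deaths, we see that
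\[
\P^A\big[\eta_1\supset[-L,L]\big]\geq e^{-O(L\log L)}\qquad(L\geq R_0).
\]
Let $T_{k-1}\leq t\leq T_k$ and put $L:=3\ell_kR_k$. By Proposition~\ref{P:surv} and the Markov property, $\P^A[\eta_t\neq\emptyset]\geq e^{-O(L\log L)}$. As $k\to\infty$, we have $\log L/\log T_{k-1}\to1.001\cdot10/150<1/10$, which gives the first claim. The second follows since the finite range implies $\E^A[|\eta_t|]=O(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pos}]
The bound on $\overline\nu$ again follows from Proposition~\ref{P:surv}. For the process started from $\emptyset$, Lemma~\ref{L:flag} and (\ref{Uk}) show that the origin is fertile at time $t$ with probability at most $\P[(0,t)\in\Ui]\leq1/100$. The function $f(t):=\P^\emptyset[0\in\eta_t]$ therefore satisfies $f'\leq2/100+h-f$ and $f(0)=0$. Since $h\leq1/100$, we conclude that $f(t)\leq1/10$ for all $t$.
\end{proof}

\appendix
\section{Construction of the tests}

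The program $P_k$ depends on $P_{k+1}$ only through the statements that it tests. We implement all tests by one Turing machine, which receives its own code as part of its input.

\begin{proof}[Proof of Lemma~\ref{L:exist}]
Fix a universal one-tape Turing machine with polynomial overhead. For any string $\pi$ of length at most $\ell_0$, let $P_k(\pi)$ be the program of Subsection~\ref{S:prog}, with each test replaced by the following circuit.

The circuit follows the universal machine for $n_k:=2^{\lfloor\ell_k/100\rfloor}$ steps. The machine runs the code $\pi$ on an input consisting of $\pi$, $\ell_0$, $k$, the name of the test, and the components of its signals. There is one gate for each time, tape position, and symbol, where a symbol also records the state of the head if it is present. As in the usual tableau of a computation, each gate after time zero is a union of intersections of three gates of the preceding time.

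At time zero we need the components $\sigma_{p,c}$, their negations, and constants. For the negation of $\sigma_{p,c}$ we use $\bigcup_{\tilde c\neq c}\sigma_{p,\tilde c}$. For `true' we use the intersection of the presence bits, and for `false' we shift this value out of $\square$. The output is the gate that indicates acceptance, intersected with the presence bits.

If each signal has exactly the components $\sigma_{p,z-x}$ on, for some site $z$, then the circuit reproduces the computation. By monotonicity it is therefore a test, provided that the machine decides the intended statement within $n_k$ steps. We intersect the test for rank $a$ in the definition of $E$ with the further test $[g\text{ is a seed cell of rank }a]$, which uses $\sn$ alone. This preserves the defining properties of a test. It also makes the test off outside the seed cells of rank $a$ whenever $\sn$ shows at most $y$, as was used in Step~3 of the proof of Proposition~\ref{P:sound}.

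There are $O(\ell_k^2)$ tests with $O(n_k^2)$ gates each, and $\ell_k^{O(1)}$ other gates and inputs. Thus $P_k(\pi)$ has size at most $G_k^{1/10}$, whatever $\pi$ is. Its gates fall into a bounded number of families, indexed by integers in explicit ranges. We number them family by family, in lexicographic order. Given $\pi$, $\ell_0$, $k$, and the number of a gate, one can compute its type and its inputs in time polynomial in $\ell_k$. This does not involve running $\pi$, which enters only through the first row of the tableaux. The same is true for $v[d]$ and $w(v,d)$. It is hence also true for the number of cells, and for the kind, window, and links of a given cell, in the node that evaluates $P_{k+1}(\pi)$.

Consequently there is a single algorithm, independent of $\pi$, $\ell_0$, and $k$, that does the following in time polynomial in $\ell_k$. Given the input described above, it recovers the offsets shown by the signals from their residues modulo the primes up to $\ell_k^2$. It then decides the named statement for the node that evaluates $P_{k+1}(\pi)$.

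Now let $\pi$ be the code of this algorithm. If $\ell_0$ is large enough, then $\pi$ has length at most $\ell_0$, and for each $k$ the universal machine halts within $n_k$ steps. The programs $P_k:=P_k(\pi)$ then have the required properties.
\end{proof}

\end{document}
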